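\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tlin}{t_{\mathrm{lin}}}

\begin{document}

\title[Commutation and mixing for log-concave measures]{Commutation and Polylogarithmic Mixing in Log-concave Markov Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A log-concave probability measure on $\R^n$ satisfies the Bakry-Emery condition $BE(0,\infty)$, and in general nothing better. We show that its diffusion semi-group nevertheless retains, up to logarithms of the dimension, several features of positive curvature. After normalizing the spectral gap, the mixing time from any point agrees with the time needed by the mean of the process to settle, up to lower order and polylogarithmic terms. In particular, reflected Brownian motion started at the center of a symmetric isotropic convex body mixes in time $O(\log^3 n)$, where the classical arguments give $O(\sqrt n)$. The proof builds on the recent log-Sobolev inequality for subgaussian log-concave measures. We also prove a commutation property for every smooth convex potential, with the spectral gap in place of the curvature. It implies that the mixing time from a typical point is $O(\log n)$, which is optimal.
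\end{abstract}

\maketitle

\section{Introduction}

Let $\mu=e^{-V}dx$ be a probability measure on $\R^n$ and $(P_t)_{t\geq0}$ the semi-group generated by $L=\Delta-\nabla V\cdot\nabla$. When $\Hess V\geq\rho>0$, the theory of Bakry and Emery \cite{BE,BGL} gives the commutation property $|\nabla P_tf|^2\leq e^{-2\rho t}P_t|\nabla f|^2$ and a log-Sobolev inequality. It follows that the diffusion forgets a reasonable starting point in time of order $\rho^{-1}\log n$. In their study of local inequalities, Duggal, Malliaris, Melbourne and Roberto \cite{DMMR} investigate what survives for large $n$ when $V$ is merely convex, with the conjecture of Kannan, Lov\'asz and Simonovits \cite{KLS} as a motivation. That conjecture is now a theorem \cite{BKL,BK}: linear functions determine the spectral gap of a log-concave measure up to a universal factor. Our main result is that they also determine its mixing time, from every starting point.

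Let $\lambda>0$ be the spectral gap of $\mu$, that is, the best constant in $\lambda\Var_\mu(f)\leq\int|\nabla f|^2d\mu$. We call a log-concave probability measure \emph{normalized} if it has a density, its barycenter is $0$ and $\lambda\geq1$. Write $\nu_t^x$ for the law at time $t$ of the diffusion started at $x$, $b(\nu)$ for the barycenter of $\nu$ and $H(\nu|\mu)$ for the relative entropy. Set
$$
\tmix(x,\delta)=\inf\{t>0: H(\nu_t^x|\mu)\leq\delta\},
\qquad
\tlin(x)=\inf\{t\geq0: |b(\nu_s^x)|\leq1 \text{ for all } s\geq t\}.
$$

\begin{thm}\label{thm:mixing}
There are universal constants $C,\delta_o>0$ such that, for every normalized log-concave measure $\mu$ on $\R^n$, every $x$ in its support and every $\delta\in(0,\delta_o]$,
$$
\sqrt{\tlin(x)}\ \leq\ \sqrt{\tmix(x,\delta)}\ \leq\ \sqrt{\tlin(x)}+C\log^{3/2}\Big(\frac{2n+|x|^2}{\delta}\Big).
$$
In particular, if $\mu$ is even then $\tmix(0,\delta)\leq C^2\log^3(2n/\delta)$.
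\end{thm}

By \cite{BKL}, every isotropic log-concave measure (centered, with identity covariance) has $\lambda\geq c$ for a universal $c>0$. It is therefore normalized after a universal dilation. Hence \emph{reflected Brownian motion started at the center of a symmetric isotropic convex body mixes in time $O(\log^3n)$}. The Gaussian measure shows that the exponent $3$ in Theorem \ref{thm:mixing} cannot be replaced by anything smaller than $1$. We do not know its best value.

The spectral gap alone does not give such a bound, because the density of $\nu_1^x$ typically has an $L^2(\mu)$ norm exponential in $n$. Combining it with Wang's Harnack inequality \cite{Wang} gives a time of order $\sqrt n$. The log-Sobolev inequality of Lee and Vempala \cite{LV}, whose constant is the diameter of the support, cannot do better. To the best of our knowledge no general bound below $\sqrt n$ was known, and the cost of such a ``cold start'' is a recurring issue in sampling, see \cite{KV}. Salez \cite{Salez} bounded the width of the window in which a non-negatively curved diffusion mixes, whereas Theorem \ref{thm:mixing} concerns its location.

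Theorem \ref{thm:mixing} comes from a functional inequality. Say that a probability measure $\nu$ has \emph{tails of size $\sigma$} if
$$
\nu(\{x:|\langle x,u\rangle|>r\})\leq2e^{-r^2/\sigma^2}\qquad\text{for all unit vectors $u$ and all } r>0 .
$$
No convexity is required of $\nu$. Let $I(\nu|\mu)$ denote the relative Fisher information.

\begin{thm}\label{thm:lsi}
There is a universal constant $C$ with the following property. Let $\mu$ be a normalized log-concave measure on $\R^n$, $\sigma\geq1$, $\delta\in(0,1]$ and $\ell=\log(2n\sigma/\delta)$. Then every $\nu$ with tails of size $\sigma$ satisfies
$$
H(\nu|\mu)\leq C\big(\sigma\sqrt{\ell}+\ell\big)\,I(\nu|\mu)+\delta .
$$
\end{thm}

The important point is that the constant is of order $\sigma$ rather than $\sigma^2$. The local log-Sobolev inequality shows that $\nu_t^x$ has tails of size $O(\sqrt t)$ around its mean. Up to logarithms, the entropy thus decays at rate $1/\sqrt t$, while a rate $1/t$ would only give polynomial decay.

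Our last main result returns to the commutation property. In \cite[Theorem 1.3]{DMMR}, the bound $|\nabla P_tf|^p\leq e^{-\beta t}g\,(P_t|\nabla f|^{p/(p-1)})^{p-1}$ is obtained when there is a function $g\geq1$ with $Lg/g\leq p\rho-\beta$, where $\rho(x)$ is the smallest eigenvalue of $\Hess V(x)$. Related contraction estimates under variable curvature bounds are in \cite{CFG}. For convex $V$ and $p\geq2$, it turns out that no hypothesis is needed.

\begin{thm}\label{thm:commutation}
Let $V\colon\R^n\to\R$ be smooth and convex, and let $\lambda$ be the spectral gap of the probability measure $\mu=e^{-V}dx$.\\
$(i)$ There are functions $\kappa_t\colon\R^n\to[0,1]$ such that, for all $p\geq2$, $t\geq0$ and $f\in\mathcal C^1$ with bounded gradient,
$$
|\nabla P_tf|^p\leq\kappa_t\,\big(P_t|\nabla f|^{\frac p{p-1}}\big)^{p-1},
$$
and
$$
\|\kappa_t\|_{L^2(\mu)}\leq\sqrt n\,e^{-\lambda t},
\qquad
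\kappa_t(x)\leq\sqrt n\,e^{-\lambda t}\exp\Big(\lambda\int|x-y|^2d\mu(y)\Big)^{1/2},
$$
the square root being taken inside the exponential.\\
$(ii)$ Conversely, if $|\nabla P_tf|^2\leq e^{-\beta t}g\,P_t|\nabla f|^2$ for all such $f$ and $t$, with $g$ locally bounded, then $\beta\leq2\lambda$.\\
$(iii)$ For all $t\geq1/\lambda$,
$$
\int H(\nu_t^x|\mu)\,d\mu(x)\leq n\,e^{1-\lambda t}.
$$
\end{thm}

The left hand side in $(iii)$ is the mutual information between the stationary process at times $0$ and $t$. Thus, with no symmetry assumption, the mixing time from a $\mu$-typical point is at most $\lambda^{-1}(\log n+O(1))$. This is optimal up to a factor $2$. For general log-concave measures, a polynomial decay of the mutual information was obtained in \cite{LMW}. Item $(iii)$ is not a consequence of $BE(0,\infty)$, since it fails on flat tori (Example \ref{ex:torus}).

Theorems \ref{thm:mixing} and \ref{thm:lsi} use one deep recent result as a black box. This is the solution of a conjecture of Bizeul \cite{Bizeul} in the preprint \cite{OpenAI}, stated as Theorem \ref{thm:subgaussian} below. The KLS theorem is used only to pass from isotropic to normalized measures. Theorem \ref{thm:commutation} uses neither.

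\bigskip

The paper is organized as follows. Section \ref{sec:framework} collects the background. In Section \ref{sec:gap} we prove Theorem \ref{thm:commutation} by letting the semi-group act on matrices. Section \ref{sec:lsi} contains the proof of Theorem \ref{thm:lsi}, whose main step shows that a log-concave measure has heavy tails in very few directions. In Section \ref{sec:mixing} we deduce Theorem \ref{thm:mixing}, discuss examples and give a version in discrete time.

\section{The log-concave framework}\label{sec:framework}

It is useful to keep in mind the Ornstein-Uhlenbeck semi-group. There $\mu$ is the standard Gaussian measure, $\lambda=1$, and $\nu_t^x$ is Gaussian with mean $e^{-t}x$ and covariance $(1-e^{-2t})\Id$. A direct computation gives
$$
H(\nu_t^0|\mu)\geq\frac n4e^{-4t},\qquad\int H(\nu_t^x|\mu)\,d\mu(x)\geq\frac n2e^{-2t}.
$$
These are the lower bounds mentioned in the introduction.

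From now on $c,C$ denote positive universal constants that may change from line to line. Constants with a subscript are universal and fixed.

\subsection{The semi-group}

Let $\mu=e^{-V}dx$ be a probability measure with $V\colon\R^n\to(-\infty,+\infty]$ convex, and let $K$ be its support. The form $\int|\nabla f|^2d\mu$ on $\mathcal C_c^\infty(\R^n)$ is closable. We denote the domain of its closure by $W^{1,2}(\mu)$ and the associated semi-group by $P_tf(x)=\int fd\nu_t^x$, $x\in K$. When $\mu$ is uniform on a convex body, the process is Brownian motion with generator $\Delta$ and normal reflection. For $\nu=f^2\mu$ with $f\geq0$ we set
$$
H(\nu|\mu)=\Ent_\mu(f^2),\qquad I(\nu|\mu)=4\int|\nabla f|^2d\mu .
$$
Both are $+\infty$ if $\nu$ has no density, and $I=+\infty$ if $f\notin W^{1,2}(\mu)$.

The space $(K,|\cdot|,\mu)$ is $RCD(0,\infty)$, and $P_t$ is the gradient flow of $H(\cdot|\mu)$ for the Wasserstein distance $W_2$, see \cite{ASZ,AGS}. In particular, let $\nu$ be a probability measure on $K$ with finite second moment and $\nu_t=\int\nu_t^xd\nu(x)$. Then $t\mapsto H(\nu_t|\mu)$ is locally absolutely continuous on $(0,\infty)$, and
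\begin{equation}\label{eq:flow}
H(\nu_t|\mu)\leq\frac{W_2^2(\nu,\mu)}{2t},\qquad\frac d{dt}H(\nu_t|\mu)=-I(\nu_t|\mu)\quad\text{for a.e. } t .
\end{equation}
The local log-Sobolev inequality $\Ent_{\nu_t^x}(f^2)\leq4tP_t|\nabla f|^2(x)$ holds as well \cite{BGL,DMMR}. By Herbst's argument, for every unit vector $u$,
\begin{equation}\label{eq:herbst}
\nu_t^x\big(\{y:|\langle y-b(\nu_t^x),u\rangle|>r\}\big)\leq2e^{-r^2/4t}.
\end{equation}

\subsection{Concentration}

Assume that $\mu$ is normalized. Its covariance is then at most $\Id$. The Poincar\'e inequality also gives, for $1$-Lipschitz $f$ (see \cite[Section 4.4]{BGL}),
\begin{equation}\label{eq:GM}
\mu\Big(f>\int fd\mu+r\Big)\leq Ce^{-cr}.
\end{equation}
Let $\eta\leq4\mu$ be another log-concave probability measure. Then $\int\langle x,u\rangle^2d\eta\leq4$ for unit $u$. By Borell's lemma, $\log\int e^{\langle\theta,x-b(\eta)\rangle}d\eta\leq C|\theta|^2$ for $|\theta|\leq c$. The variational formula for the entropy therefore yields
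\begin{equation}\label{eq:borell}
|b(\eta)|\leq2,\qquad|b(\nu)-b(\eta)|\leq C\big(\sqrt{H(\nu|\eta)}+H(\nu|\eta)\big)\quad\text{for all }\nu .
\end{equation}

\subsection{Subgaussian measures}

\begin{defn}
A probability measure $\eta$ satisfies $SG(\Lambda)$ if $|b(\nu)-b(\eta)|^2\leq\Lambda H(\nu|\eta)$ for all $\nu$. Equivalently, $\int e^{\langle\theta,x-b(\eta)\rangle}d\eta\leq e^{\Lambda|\theta|^2/4}$ for all $\theta\in\R^n$.
\end{defn}

\begin{thm}[\cite{OpenAI}]\label{thm:subgaussian}
There is a universal constant $C_0\geq1$ such that every log-concave probability measure $\eta$ on $\R^n$ that has a density and satisfies $SG(\Lambda)$ also satisfies
$$
\Ent_\eta(f^2)\leq C_0\Lambda\int|\nabla f|^2d\eta,\qquad f\in\mathcal C_c^\infty(\R^n).
$$
\end{thm}

By the theorem of Otto and Villani \cite{OV}, such a measure satisfies
\begin{equation}\label{eq:T2}
W_2^2(\nu,\eta)\leq C_0\Lambda\,H(\nu|\eta)\qquad\text{for all }\nu .
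\end{equation}
We will also use McCann's theorem \cite{McCann} that $H(\cdot|\eta)$ is convex along $W_2$-geodesics when $\eta$ is log-concave.

\section{The spectral gap as a substitute for curvature}\label{sec:gap}

\subsection{Commutation}

In this subsection $V$ is smooth and convex on $\R^n$. Let $X_t=X_t^x$ solve
$$
dX_t=\sqrt2\,dB_t-\nabla V(X_t)\,dt,\qquad X_0=x,
$$
with the same Brownian motion for all $x$. The Jacobian matrix $J_t=\partial X_t^x/\partial x$ solves $J_t'=-\Hess V(X_t)J_t$ with $J_0=\Id$. Hence $\|J_t\|_{op}\leq1$, and
\begin{equation}\label{eq:gradient}
\nabla P_tf(x)=\E[J_t^T\nabla f(X_t)]
\end{equation}
for $f\in\mathcal C^1$ with bounded gradient. For vector fields $u$ and matrix fields $A$ define
$$
R_tu(x)=\E[J_t^Tu(X_t)],\qquad S_tA(x)=\E[J_t^TA(X_t)J_t].
$$
Matrices carry the Hilbert-Schmidt norm unless otherwise stated. We need two lemmas. The first is a Feynman-Kac formula.

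\begin{lem}\label{lem:FK}
$(R_t)$ and $(S_t)$ are self-adjoint contraction semi-groups on the corresponding spaces $L^2(\mu)$. Their generators are the closures of the operators
$$
u\mapsto Lu-(\Hess V)u,\qquad A\mapsto LA-(\Hess V)A-A\Hess V,
$$
defined on smooth compactly supported fields.
\end{lem}

The first of these is the operator of Helffer and Sj\"ostrand \cite{HS}. The second lemma is essentially known; see \cite{GS} for its analogue on convex domains. What matters for us is that $u$ need not be a gradient.

\begin{lem}\label{lem:forms}
For every $u\in\mathcal C_c^\infty(\R^n;\R^n)$,
$$
\int\big(\|\nabla u\|^2+\langle\Hess V\,u,u\rangle\big)d\mu\geq\lambda\int|u|^2d\mu .
$$
\end{lem}

We first deduce the theorem, and prove the lemmas afterwards.

\begin{proof}[Proof of Theorem \ref{thm:commutation}]
Let $A$ be a smooth compactly supported matrix field. Apply Lemma \ref{lem:forms} to each column of $A$, and use that $\tr(A\Hess V\,A^T)\geq0$. This gives
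$$
\int\Big(\|\nabla A\|^2+\tr(A^T\Hess V\,A)+\tr(A\Hess V\,A^T)\Big)d\mu\geq\lambda\int\|A\|^2d\mu .
$$
By Lemma \ref{lem:FK}, the operator $S_t$ therefore has norm at most $e^{-\lambda t}$. The constant field $\Id$ has norm $\sqrt n$ in $L^2(\mu)$. So $A_t\coloneqq S_t\Id=\E[J_t^TJ_t]$ satisfies
\begin{equation}\label{eq:contraction}
\int\|A_t\|^2d\mu\leq ne^{-2\lambda t},\qquad\int\E\|J_t\|^2d\mu=\langle S_t\Id,\Id\rangle_{L^2(\mu)}\leq ne^{-\lambda t}.
\end{equation}

To prove $(i)$, set $\kappa_t=\|A_t\|_{op}\leq1$. For a unit vector $v$ and $p\geq2$ we have $\E|J_tv|^p\leq\E|J_tv|^2\leq\kappa_t$. The commutation property follows from \eqref{eq:gradient} and H\"older's inequality, and the $L^2$ bound from \eqref{eq:contraction}.

For the pointwise bound, note that $A_t=S_sA_{t-s}$ implies $\kappa_t\leq P_s\kappa_{t-s}$ for $0<s\leq t$. Wang's Harnack inequality \cite{Wang} reads $(P_sh(x))^2\leq P_s(h^2)(y)\,e^{|x-y|^2/2s}$. Take logarithms, integrate in $y$ and use Jensen's inequality. With $m=\int|x-y|^2d\mu(y)$ we get
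$$
\kappa_t(x)\leq\|\kappa_{t-s}\|_{L^2(\mu)}\,e^{m/4s}\leq\sqrt n\exp\Big(-\lambda t+\lambda s+\frac m{4s}\Big).
$$
Choose $s=\sqrt{m/4\lambda}$. If this exceeds $t$, the claimed bound is larger than $1$ and there is nothing to prove.

For $(ii)$, let $f\in\mathcal C_c^\infty$ have mean zero. The oscillation of $P_tf$ on a ball containing the support of $f$ is $O(e^{-\beta t/2})$. Hence $\int fP_tf\,d\mu=O(e^{-\beta t/2})$, and the spectral measure of $f$ is carried by $[\beta/2,\infty)$. Such functions are dense among the functions of mean zero, so $\lambda\geq\beta/2$.

For $(iii)$, let $y$ have law $\mu$ and be independent of the Brownian motion. Then $(X_t^x,X_t^y)$ is a coupling of $\nu_t^x$ and $\mu$. Fix the Brownian path and apply the Poincar\'e inequality to each coordinate of $x\mapsto X_t^x$. By \eqref{eq:contraction},
$$
\int W_2^2(\nu_t^x,\mu)\,d\mu(x)\leq\E\iint|X_t^x-X_t^y|^2d\mu(x)d\mu(y)\leq\frac2\lambda\int\E\|J_t\|^2d\mu\leq\frac{2n}\lambda e^{-\lambda t}.
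$$
Use this at time $t-1/\lambda$, and then \eqref{eq:flow} over the remaining time $1/\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:FK}]
By the Markov property and $\|J_t\|_{op}\leq1$, both families are contraction semi-groups. It\^o's formula shows that they are strongly continuous and that their generators extend the stated operators. It is thus enough to show that these operators are essentially self-adjoint.

Each has the form $L-Q(x)$, with $Q$ smooth, symmetric and positive semi-definite. Let $w\in L^2(\mu)$ solve $(1-L+Q)w=0$ in the sense of distributions. Then $w$ is smooth, and for $\chi\in\mathcal C_c^\infty$,
$$
0=\int\langle(1-L+Q)w,\chi^2w\rangle\,d\mu\geq\int\big(\chi^2-|\nabla\chi|^2\big)|w|^2d\mu .
$$
Letting $\chi$ increase to $1$ with $\nabla\chi\to0$ uniformly gives $w=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:forms}]
We show that $R_t$ has norm at most $e^{-\lambda t}$. Let $\mathcal G$ be the closure of $\{\nabla f:f\in\mathcal C_c^\infty\}$ in $L^2(\mu;\R^n)$. It contains $\nabla f$ for all $f\in W^{1,2}(\mu)$. By \eqref{eq:gradient} we have $R_t\nabla f=\nabla P_tf$. So $\mathcal G$ is invariant, and by the spectral theorem $R_t$ has norm at most $e^{-\lambda t}$ on $\mathcal G$.

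Since $R_t$ is self-adjoint, $\mathcal G^\perp$ is invariant too. Linear functions belong to $W^{1,2}(\mu)$, so constant fields belong to $\mathcal G$. Hence every field in $\mathcal G^\perp$ has mean zero. For $w\in\mathcal G^\perp$ and $t>0$, the convexity of $V$ and the Poincar\'e inequality give
$$
\frac d{dt}\int|R_tw|^2d\mu\leq-2\int\|\nabla R_tw\|^2d\mu\leq-2\lambda\int|R_tw|^2d\mu .\qedhere
$$
\end{proof}

\subsection{Maxima of linear forms}

The next section requires the following consequence. Estimates of this type were obtained by Eldan and Lehec \cite{EL} through stochastic localization, with a constant related to the thin-shell problem in place of $\lambda^{-1/2}$.

\begin{prop}\label{prop:max}
Let $\mu$ be a centered log-concave measure with a density and spectral gap $\lambda$. For every non-empty finite set $T$ of unit vectors,
$$
\int\max_{u\in T}\langle x,u\rangle\,d\mu(x)\leq\sqrt{2\lambda^{-1}(2+\log n)\log|T|}.
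$$
\end{prop}

\begin{proof}
Convolution with a Gaussian of covariance $s\,\Id$ makes $V$ smooth and increases $1/\lambda$ by at most $s$. So we may assume that $V$ is smooth. Let $X_0$ have law $\mu$ and set $f_u=\langle\cdot,u\rangle$. By It\^o's formula $f_u(X_t)=P_tf_u(X_0)+M^u$, where $M^u$ is the terminal value of a centered continuous martingale. Its quadratic variation is
$$
2\int_0^t|\nabla P_{t-s}f_u|^2(X_s)\,ds\leq q\coloneqq2\int_0^t\kappa_{t-s}(X_s)\,ds .
$$
Here $q$ does not depend on $u$, and $\E q\leq2\int_0^\infty\min(1,\sqrt ne^{-\lambda s})\,ds=(2+\log n)/\lambda$. For $\theta>0$ we have $\E\sum_ue^{\theta M^u-\theta^2q/2}\leq|T|$. By Jensen's inequality,
$$
\E\max_{u\in T}M^u\leq\frac{\log|T|}\theta+\frac\theta2\,\E q .
$$
Optimize in $\theta$ and let $t\to\infty$, using that $P_tf_u\to0$ in $L^2(\mu)$.
\end{proof}

\section{A restricted log-Sobolev inequality}\label{sec:lsi}

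The aim of this section is Theorem \ref{thm:lsi}, and $\mu$ is normalized throughout. We will add to $V$ a convex penalty that is almost invisible both to $\mu$ and to measures with tails of size $\sigma$. The penalized measure will satisfy $SG(\Lambda)$ with $\Lambda$ of order $\sigma$, up to logarithms.

Apply Proposition \ref{prop:max} to $T\cup(-T)$ and use \eqref{eq:borell}. We find a number $D$, with $1\leq D\leq C\log(2n)$, such that every log-concave probability measure $\eta\leq2\mu$ satisfies
\begin{equation}\label{eq:max}
\int\max_{u\in T}\langle x-b(\eta),u\rangle\,d\eta\leq\sqrt{D\log(2|T|)}
\end{equation}
for all non-empty finite sets $T$ of unit vectors. By \eqref{eq:borell} there is also $c_1>0$ such that, for log-concave $\eta\leq4\mu$ and $\Lambda\geq1/c_1$,
\begin{equation}\label{eq:small}
H(\nu|\eta)\leq c_1\Lambda\quad\Longrightarrow\quad|b(\nu)-b(\eta)|^2\leq\tfrac12\Lambda\,H(\nu|\eta).
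\end{equation}

\begin{defn}
Let $\eta$ satisfy $SG(\Lambda)$ and let $k>0$. A unit vector $v$ is \emph{$k$-heavy} if there is a probability measure $\nu$ with
$$
H(\nu|\eta)\leq k\qquad\text{and}\qquad\langle b(\nu)-b(\eta),v\rangle\geq\tfrac14\sqrt{k\Lambda}.
$$
\end{defn}

These are the directions in which $SG(\Lambda)$ is nearly saturated at entropy level $k$. The first lemma says that there are few of them. It is close in spirit to the dual Sudakov problem studied in \cite{MMP}.

\begin{lem}\label{lem:heavy}
There are universal constants $\varepsilon\in(0,1)$ and $C_1$ with the following property. Let $\eta\leq2\mu$ be a log-concave probability measure satisfying $SG(\Lambda)$, with $\Lambda\geq C_1D$, and let $k\geq c_1\Lambda$. Let $T$ be a set of $k$-heavy vectors such that $\langle v,v'\rangle\leq\varepsilon$ for all distinct $v,v'\in T$. Then
$$
|T|\leq\exp(C_1Dk/\Lambda).
$$
\end{lem}

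The second lemma halves the subgaussian constant by penalizing these directions.

\begin{lem}\label{lem:halving}
There is a universal constant $C_2$ with the following property. Let $\sigma\geq1$ and $\Lambda\geq C_2(\sigma\sqrt D+D)$. Let $\eta\leq2\mu$ be a log-concave probability measure satisfying $SG(\Lambda)$. Then there is a convex function $\psi\geq0$ of class $\mathcal C^1$ such that\\
$(i)$ $\mu(\psi>0)\leq Ce^{-c\Lambda}$;\\
$(ii)$ $\|\nabla\psi\|_{L^2(\nu)}\leq C\sigma e^{-c\Lambda^2/\sigma^2}$ for every $\nu$ with tails of size $\sigma$;\\
$(iii)$ the probability measure $\eta'$ proportional to $e^{-\psi}\eta$ satisfies $SG(\Lambda/2)$.
\end{lem}

Again we prove the theorem first.

\begin{proof}[Proof of Theorem \ref{thm:lsi}]
Let $\Lambda_*=B(\sigma\sqrt\ell+\ell)$, where $B$ is a large universal constant. Since $D\leq C\ell$, Lemma \ref{lem:halving} applies for all $\Lambda\geq\Lambda_*$. Let $m$ be a large integer and set $\Lambda_j=2^{m-j}\Lambda_*$ for $0\leq j\leq m$. We construct convex functions $\phi_j\geq0$ such that the probability measures $\eta_j=Z_j^{-1}e^{-\phi_j}\mu$ satisfy $SG(\Lambda_j)$, with $Z_j\geq1-\delta/4$. In particular $\eta_j\leq2\mu$.

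Start with $\phi_0=|x|^2/\Lambda_0$. Then $\eta_0$ is $(2/\Lambda_0)$-uniformly log-concave, so it satisfies $SG(\Lambda_0)$. Given $\phi_j$, let $\psi_j$ be the function that Lemma \ref{lem:halving} associates with $\eta_j$ and $\Lambda_j$, and put $\phi_{j+1}=\phi_j+\psi_j$. At each step, $(i)$ gives
$$
Z_j\geq1-\int\phi_0\,d\mu-\sum_{i<j}\mu(\psi_i>0)\geq1-\frac n{\Lambda_0}-Ce^{-cB\ell}\geq1-\frac\delta4,
$$
provided $B$ and $m$ are large. So the construction can be continued up to $j=m$.

Write $\phi=\phi_m$ and $Z=Z_m$. For $f\in\mathcal C_c^\infty$, apply Theorem \ref{thm:subgaussian} to $\eta_m$ and the compactly supported $\mathcal C^1$ function $fe^{\phi/2}$. This gives
$$
\Ent_\mu(f^2)+\int(\phi+\log Z)f^2d\mu\leq C_0\Lambda_*\int\big|\nabla f+\tfrac12f\nabla\phi\big|^2d\mu .
$$
Since $\phi\geq0$ and $-\log Z\leq\delta/2$, we obtain
$$
\Ent_\mu(f^2)\leq2C_0\Lambda_*\int|\nabla f|^2d\mu+\frac12\int\big(C_0\Lambda_*|\nabla\phi|^2+\delta\big)f^2d\mu .
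$$
As $\nabla\phi$ is locally bounded, this extends by density to compactly supported $f\in W^{1,2}(\mu)$. It then extends to all $f\in W^{1,2}(\mu)$ by cut-off and Fatou's lemma. Hence
$$
H(\nu|\mu)\leq\frac{C_0\Lambda_*}2\Big(I(\nu|\mu)+\|\nabla\phi\|_{L^2(\nu)}^2\Big)+\frac\delta2 .
$$
If $\nu$ has tails of size $\sigma$, then $(ii)$ gives
$$
\|\nabla\phi\|_{L^2(\nu)}\leq\frac{C\sigma\sqrt n}{\Lambda_0}+C\sigma e^{-cB^2\ell}.
$$
Now $\Lambda_*\leq CB\sigma\ell$ and $\sigma^3/\delta\leq e^{3\ell}$. Therefore $C_0\Lamb_*\|\nabla\phi\|^2_{L^2(\nu)}\leq\delta$ for $B$ and $m$ large, which proves the theorem.
\end{proof}

The idea behind Lemma \ref{lem:heavy} is to observe $X\sim\eta$ through Gaussian noise. If the observation is shifted in a heavy direction, the best estimate of $X$ moves by a fixed fraction of the shift. But if the direction is drawn from a large almost orthogonal family, the shift is nearly indistinguishable from the noise. This last point is the soft covering phenomenon of information theory \cite{Wyner}.

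\begin{proof}[Proof of Lemma \ref{lem:heavy}]
Translate so that $b(\eta)=0$. We only use log-concavity, \eqref{eq:T2} and \eqref{eq:max}, which are invariant under translation. Set
$$
\gamma=\frac1{16C_0},\qquad\varepsilon=\Big(\frac\gamma{16}\Big)^2,\qquad N=\frac{C_1Dk}\Lambda,\qquad h=\frac N{16}\sqrt{\frac\Lambda k},\qquad\tau^2=\frac{h^2}N,
$$
where $C_1>\max(2^{15}\gamma^{-2},(c_1\varepsilon)^{-1})$. The hypotheses give $1/\varepsilon\leq N\leq k$. Suppose that the conclusion fails. Passing to a subset, we may assume that $|T|=\lceil e^N\rceil$.

Let $X$ have law $\eta$, let $G$ be an independent standard Gaussian vector, and put $Y=X+\tau G$. The density $e^{-U}$ of $Y$ is log-concave by Pr\'ekopa's theorem. The function $\Phi(y)=\frac12|y|^2-\tau^2U(y)$ satisfies
$$
\nabla\Phi(y)=\E[X\,|\,Y=y],\qquad\Hess\Phi(y)=\tau^{-2}\Cov(X\,|\,Y=y).
$$
Thus $0\leq\Hess\Phi\leq\Id$.

\smallskip
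\emph{Step 1: the estimate follows the shift.} We claim that every $k$-heavy vector $v$ satisfies
\begin{equation}\label{eq:follows}
\E\langle\nabla\Phi(Y+hv),v\rangle\geq\gamma h/4 .
\end{equation}
Let $\nu$ be as in the definition. Let $(X,X+F)$ be a $W_2$-optimal coupling of $\eta$ and $\nu$, independent of $G$. By the choice of $\nu$ and \eqref{eq:T2},
$$
\E\langle F,v\rangle\geq\tfrac14\sqrt{k\Lambda},\qquad\E|F|^2\leq C_0k\Lambda .
$$
Take $\alpha=4\gamma h/\sqrt{k\Lambda}=\gamma N/(4k)$, which lies in $[0,1]$. Then
$$
\E|hv-\alpha F|^2\leq h^2(1-2\gamma+16C_0\gamma^2)=(1-\gamma)h^2 .
$$
Decompose
$$
Y+hv=(X+\alpha F)+(\tau G+hv-\alpha F).
$$
By displacement convexity, the law of $X+\alpha F$ has entropy at most $\alpha k$ relative to $\eta$. Given $(X,F)$, the second summand is a translate of $\tau G$. We use the chain rule and the convexity of relative entropy, together with its contraction under the addition map. They give
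$$
H\big(\mathrm{Law}(Y+hv)\,\big|\,\mathrm{Law}(Y)\big)\leq\alpha k+\frac{\E|hv-\alpha F|^2}{2\tau^2}\leq\frac{\gamma N}4+\frac{(1-\gamma)N}2=\frac N2-\frac{\gamma N}4 .
$$
The left hand side equals $\E U(Y+hv)-\E U(Y)$. Since $\E Y=0$ and $\tau^2N=h^2$, it follows that
$$
\E\Phi(Y+hv)-\E\Phi(Y)\geq\frac{h^2}2-\tau^2\Big(\frac N2-\frac{\gamma N}4\Big)=\frac{\gamma h^2}4 .
$$
The convexity of $\Phi$ now gives \eqref{eq:follows}.

\smallskip
\emph{Step 2: a random shift is hidden by the noise.} Let $\xi$ be uniform on $T$ and independent of $(X,G)$. Let $\varrho$ be the density of $\tau G+h\xi$ with respect to the law of $\tau G$. Then
$$
\E\varrho(\tau G)^2=\frac1{|T|^2}\sum_{v,v'\in T}e^{N\langle v,v'\rangle}\leq\frac{e^N}{|T|}+e^{\varepsilon N}\leq e^{\varepsilon N+1}.
$$
By Jensen's inequality, the corresponding relative entropy is at most $\varepsilon N+1\leq2\varepsilon N$. We apply Talagrand's transport inequality \cite{Talagrand} and the gluing lemma. They provide a standard Gaussian vector $\widetilde G$ such that $(\xi,G,\widetilde G)$ is independent of $X$ and
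$$
\E|\tau G+h\xi-\tau\widetilde G|^2\leq2\tau^2\cdot2\varepsilon N=(\gamma h/8)^2 .
$$
Put $\widetilde Y=X+\tau\widetilde G$, so that $\nabla\Phi(\widetilde Y)=\E[X|\widetilde Y]$. The map $\nabla\Phi$ is $1$-Lipschitz. Hence, by \eqref{eq:follows}, Jensen's inequality and \eqref{eq:max},
$$
\frac{\gamma h}4\leq\E\langle\nabla\Phi(Y+h\xi),\xi\rangle\leq\frac{\gamma h}8+\E\max_{u\in T}\langle\nabla\Phi(\widetilde Y),u\rangle\leq\frac{\gamma h}8+\sqrt{D\log(2|T|)} .
$$
Since $\log(2|T|)\leq2N$, we get $\gamma^2h^2\leq2^7DN$. On the other hand, $h^2=2^{-8}N^2\Lambda/k=2^{-8}C_1DN$. Thus $C_1\leq2^{15}\gamma^{-2}$, which contradicts the choice of $C_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:halving}]
All the inequalities below hold once $C_2$ is large enough. Let $k$ range over the levels $2^ic_1\Lambda$, $i\geq1$. For each $k$, choose a maximal set $T_k$ of $k$-heavy vectors with pairwise scalar products at most $\varepsilon$. By Lemma \ref{lem:heavy}, $|T_k|\leq\exp(C_1Dk/\Lambda)$. By maximality, for every $k$-heavy $v$ there is $u\in T_k$ with $\langle v,u\rangle>\varepsilon$. Define
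$$
r_k=\frac\varepsilon8\sqrt{k\Lambda},\qquad\psi(x)=\sum_k\sum_{u\in T_k}\big(\langle x,u\rangle-r_k\big)_+^2 .
$$
The sum is locally finite, so $\psi$ is convex and of class $\mathcal C^1$.

To prove $(i)$, consider a non-empty $T_k$. The function $\max_{u\in T_k}\langle x,u\rangle$ is $1$-Lipschitz. By \eqref{eq:max}, its $\mu$-mean is at most $CD\sqrt{k/\Lambda}$, which is at most $r_k/2$ because $\Lambda\geq C_2D$. So \eqref{eq:GM} gives $\mu(\psi>0)\leq\sum_kCe^{-cr_k}\leq Ce^{-c\Lambda}$.

For $(ii)$, a measure with tails of size $\sigma$ satisfies $\int(\langle x,u\rangle-r)_+^2d\nu\leq2\sigma^2e^{-r^2/\sigma^2}$. By Minkowski's inequality and $\Lambda^2\geq C_2^2D\sigma^2$,
$$
\|\nabla\psi\|_{L^2(\nu)}\leq3\sigma\sum_k\exp\Big(\frac{C_1Dk}\Lambda-\frac{\varepsilon^2k\Lambda}{128\sigma^2}\Big)\leq3\sigma\sum_ke^{-ck\Lambda/\sigma^2}\leq C\sigma e^{-c\Lambda^2/\sigma^2}.
$$

We turn to $(iii)$. By $(i)$, $z\coloneqq\int e^{-\psi}d\eta\geq1/2$. Thus $\eta'\leq4\mu$, and $|b(\eta)|,|b(\eta')|\leq2$ by \eqref{eq:borell}. Suppose that some $\nu$ with finite $H\coloneqq H(\nu|\eta')$ satisfies $|b(\nu)-b(\eta')|^2>\Lambda H/2$. By \eqref{eq:small}, $H>c_1\Lambda\geq1$. So there is a level $k$ with $H+1\leq k\leq4H$, and
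\begin{equation}\label{eq:budget}
H(\nu|\eta)+\int\psi\,d\nu=H-\log z\leq k .
\end{equation}
Moreover,
$$
|b(\nu)-b(\eta)|\geq\sqrt{k\Lambda/8}-4\geq\tfrac14\sqrt{k\Lambda}.
$$
The direction of $b(\nu)-b(\eta)$ is therefore $k$-heavy. Hence some $u\in T_k$ satisfies $\langle b(\nu),u\rangle\geq2r_k-2\geq3r_k/2$. By Jensen's inequality,
$$
\int\psi\,d\nu\geq\frac{r_k^2}4=\frac{\varepsilon^2k\Lambda}{256}>k .
$$
This contradicts \eqref{eq:budget}.
\end{proof}

\begin{rem}
The order $\sigma$ in Theorem \ref{thm:lsi} cannot be improved. Take for $\mu$ a normalized two-sided exponential measure on $\R$, and for $\nu$ the Gaussian measure with mean $\sigma$ and variance $1$. Then $H(\nu|\mu)$ is of order $\sigma$ for large $\sigma$, while $I(\nu|\mu)$ stays bounded.
\end{rem}

\section{Mixing from a given point}\label{sec:mixing}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Write $H(s)=H(\nu_s^x|\mu)$, which is non-increasing. For $s>\tmix(x,\delta)$, \eqref{eq:borell} gives $|b(\nu_s^x)|\leq C\sqrt\delta$. This is at most $1$ if $\delta_o$ is small, which proves the first inequality and shows that $\tlin(x)$ is finite.

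For the second inequality, let $t_1=\tlin(x)$ and $\ell=\log((2n+|x|^2)/\delta)\geq1$. Define $t$ by $\sqrt t=\sqrt{t_1}+B\ell^{3/2}$, with $B$ a large universal constant. Since $W_2^2(\delta_x,\mu)\leq|x|^2+n$, the first part of \eqref{eq:flow} gives
\begin{equation}\label{eq:start}
H(s)\leq\frac{\delta e^\ell}{2s},\qquad s>0 .
\end{equation}
We must show that $H(t)\leq\delta$. By \eqref{eq:start} we may assume that $t\leq e^\ell$.

For $s\in(t_1,t]$ we have $|b(\nu_s^x)|\leq1$. By \eqref{eq:herbst}, $\nu_s^x$ then has tails of size $\sigma=3+4\sqrt t$. Moreover $\log(4n\sigma/\delta)\leq C\ell$ and $t\geq\ell$. Theorem \ref{thm:lsi}, applied with $\delta/2$, and \eqref{eq:flow} give
$$
H(s)-\frac\delta2\leq-C\sqrt{t\ell}\;H'(s)\qquad\text{for a.e. } s\in(t_1,t].
$$
Integrate from $t_1+1$ to $t$ and use \eqref{eq:start}:
$$
H(t)-\frac\delta2\leq\frac\delta2\exp\Big(\ell-\frac{t-t_1-1}{C\sqrt{t\ell}}\Big).
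$$
Finally $t-t_1\geq(\sqrt t-\sqrt{t_1})\sqrt t=B\ell^{3/2}\sqrt t$. The exponent is therefore negative for $B$ large.

If $\mu$ is even, then so is $\nu_s^0$ for every $s$, and $\tlin(0)=0$.
\end{proof}

\subsection{Examples}

\begin{ex}[Measures with symmetries]
Suppose that $\mu$ is invariant under a group of isometries whose only fixed point is the origin. Then $b(\nu_s^0)=0$ for all $s$, so $\tmix(0,\delta)\leq C\log^3(2n/\delta)$. This covers the regular simplex as well as the unit ball of any norm, once they are normalized.

When $V$ is smooth, we also obtain a commutation property at the origin. Indeed, by Pinsker's inequality,
$$
\kappa_{t+s}(0)\leq P_t\kappa_s(0)\leq\sqrt n\,e^{-s}+\sqrt{H(\nu_t^0|\mu)}.
$$
Hence $|\nabla P_tf|^2(0)\leq\delta\,P_t|\nabla f|^2(0)$ for all $f$ as soon as $t\geq C\log^3(2n/\delta)$.
\end{ex}

\begin{ex}[Flat tori]\label{ex:torus}
By the Minkowski-Hlawka theorem, there is a lattice of covolume $1$ in $\R^n$ whose dual has no non-zero vector shorter than $c\sqrt n$. The quotient torus satisfies $BE(0,\infty)$ and has $\lambda\geq cn$. Projecting onto the torus does not increase differential entropy. So, for every $x$,
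$$
H(\nu_t^x|\mu)\geq-\frac n2\log(4\pi et).
$$
The mixing time is thus at least $cn/\lambda$ from every point. The logarithmic bounds of this paper therefore depend on the Euclidean structure, and not only on the sign of the curvature.
\end{ex}

\subsection{Discrete time}

The same argument applies to the proximal sampler \cite{CCSW}. Fix a step size $h\in(0,1]$. Given $X_k$, draw $Y_k=X_k+\sqrt h\,G_k$ with $G_k$ an independent standard Gaussian vector. Then draw $X_{k+1}$ from $\mu_{Y_k}$, where $\mu_y$ is the probability measure proportional to $e^{-|x-y|^2/2h}\mu$. For potentials with bounded Hessian, an efficient implementation of these steps is given in \cite{FYC}.

\begin{prop}
Let $\mu$ be an even normalized log-concave measure, $X_0=0$ and $\delta\in(0,1/2]$. Then $H(\mathrm{Law}(X_k)|\mu)\leq\delta$ for all $k\geq Ch^{-1}\log^3\big(2n/(h\delta)\big)$.
\end{prop}

\begin{proof}
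Let $\nu_k$ be the law of $X_k$, let $H_k=H(\nu_k|\mu)$, and let $\gamma_s$ be the centered Gaussian measure with covariance $s\,\Id$. By the data processing inequality, $H_{k+1}\leq H(\nu_k*\gamma_h|\mu*\gamma_h)\leq H_k$. The convexity of relative entropy in its second argument gives $H_1\leq n/2h$.

Each $\mu_y$ is $(1/h)$-uniformly log-concave. So for $1$-Lipschitz $f$,
$$
\int e^{\theta f}d\mu_y\leq\exp\Big(\theta\int fd\mu_y+\frac{h\theta^2}2\Big).
$$
The map $y\mapsto\int fd\mu_y$ is again $1$-Lipschitz. Indeed its gradient is $h^{-1}\Cov_{\mu_y}(f,x)$, and $\mu_y$ has spectral gap at least $1/h$. The Gaussian step has the same two properties. By induction and symmetry, $\E e^{\theta\langle X_k,u\rangle}\leq e^{kh\theta^2}$ for unit $u$.

Let $\ell=\log(2n/(h\delta))$ and $t=B\ell^3$, with $B\geq1$. For $kh\leq t$ and $0<s\leq h$, the measure $\nu_k*\gamma_s$ has tails of size $\sqrt{6t}$. The measure $\mu*\gamma_s$ is log-concave and centered, with spectral gap at least $1/2$. Theorem \ref{thm:lsi}, applied after a dilation, gives
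$$
H(\nu_k*\gamma_s|\mu*\gamma_s)\leq\Lambda\,I(\nu_k*\gamma_s|\mu*\gamma_s)+\frac\delta2,\qquad\Lambda=C\sqrt{t(\ell+\log B)}.
$$
We also have $\frac d{ds}H(\nu_k*\gamma_s|\mu*\gamma_s)=-\frac12I(\nu_k*\gamma_s|\mu*\gamma_s)$, see \cite{CCSW}. Therefore, for $1\leq k\leq t/h$,
$$
H_{k+1}-\frac\delta2\leq e^{-h/2\Lambda}\Big(H_k-\frac\delta2\Big)_+ .
$$
For a large universal $B$ we have $(t-1)/2\Lambda\geq\ell$. Since $H_1\leq\delta e^\ell/2$, it follows that $H_k\leq\delta$ for all $k\geq t/h+1$.
\end{proof}

\begin{thebibliography}{DMMR24}

\bibitem[AGS14]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. Metric measure spaces with Riemannian Ricci curvature bounded from below. \emph{Duke Math. J.} 163, 2014.

\bibitem[ASZ09]{ASZ} L. Ambrosio, G. Savar\'e and L. Zambotti. Existence and stability for Fokker-Planck equations with log-concave reference measure. \emph{Probab. Theory Related Fields} 145, 2009.

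\bibitem[BE85]{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. 1123. Springer, 1985.

\bibitem[BGL14]{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem[BK26]{BK} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem[Biz23]{Bizeul} P. Bizeul. On the log-Sobolev constant of log-concave measures. arXiv preprint, 2023.

\bibitem[BKL26]{BKL} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan-Lov\'asz-Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem[CFG22]{CFG} P. Cattiaux, M. Fathi and A. Guillin. Self-improvement of the Bakry-\'Emery criterion for Poincar\'e inequalities and Wasserstein contraction using variable curvature bounds. \emph{J. Math. Pures Appl.} 166, 2022.

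\bibitem[CCSW22]{CCSW} Y. Chen, S. Chewi, A. Salim and A. Wibisono. Improved analysis for a proximal algorithm for sampling. In \emph{Conference on Learning Theory}, 2022.

\bibitem[DMMR24]{DMMR} D. Duggal, A. Malliaris, J. Melbourne and C. Roberto. Curvature and other local inequalities in Markov semigroups. arXiv preprint, March 2024.

\bibitem[EL14]{EL} R. Eldan and J. Lehec. Bounding the norm of a log-concave vector via thin-shell estimates. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116. Springer, 2014.

\bibitem[FYC23]{FYC} J. Fan, B. Yuan and Y. Chen. Improved dimension dependence of a proximal algorithm for sampling. In \emph{Conference on Learning Theory}, 2023.

\bibitem[GS04]{GS} P. Guerini and A. Savo. Eigenvalue and gap estimates for the Laplacian acting on $p$-forms. \emph{Trans. Amer. Math. Soc.} 356, 2004.

\bibitem[HS94]{HS} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Statist. Phys.} 74, 1994.

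\bibitem[KLS95]{KLS} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.

\bibitem[KV25]{KV} Y. Kook and S. Vempala. Faster logconcave sampling from a cold start in high dimension. arXiv preprint, 2025.

\bibitem[LV24]{LV} Y. T. Lee and S. Vempala. Eldan's stochastic localization and the KLS conjecture: isoperimetry, concentration and mixing. \emph{Ann. of Math.} 199, 2024.

\bibitem[LMW24]{LMW} J. Liang, S. Mitra and A. Wibisono. On independent samples along the Langevin diffusion and the unadjusted Langevin algorithm. arXiv preprint, 2024.

\bibitem[McC97]{McCann} R. McCann. A convexity principle for interacting gases. \emph{Adv. Math.} 128, 1997.

\bibitem[MMP19]{MMP} S. Mendelson, E. Milman and G. Paouris. Generalized dual Sudakov minoration via dimension-reduction: a program. \emph{Studia Math.} 244, 2019.

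\bibitem[Ope26]{OpenAI} OpenAI. A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, \url{github.com/openai/math}, September 2026.

\bibitem[OV00]{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

\bibitem[Sal25]{Salez} J. Salez. Cutoff for non-negatively curved diffusion processes. arXiv preprint, 2025.

\bibitem[Tal96]{Talagrand} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.

\bibitem[Wan97]{Wang} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.

\bibitem[Wyn75]{Wyner} A. Wyner. The common information of two dependent random variables. \emph{IEEE Trans. Inform. Theory} 21, 1975.

\end{thebibliography}

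\end{document}
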